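# Filling by complex curves and hulls of two-spheres in $\mathbb C^2$ and $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Table of contents.**

0. *Introduction.* 0.1. Fillings of real surfaces. 0.2. Sketch of the proof. 0.3. Domains of meromorphy.
1. *Deformations.* 1.1. Spinors. 1.2. Deformation of the metric near $M$.
2. *The operator $P_a$ and its properties.* 2.1. Definition and estimate. 2.2. Division by $s$.
3. *A continuum of monopoles.* 3.1. Three systems of equations. 3.2. The energy estimate. 3.3. Compactness and the Kähler ends. 3.4. Counting solutions.
4. *Construction of the family of curves.* 4.1. Shrinking the tube. 4.2. Proof of Theorem 1.
5. *Continuity principles and hulls.* 5.1. Stein surfaces. 5.2. Domains of meromorphy. 5.3. Examples.

References.

## 0. Introduction.

### 0.1. Fillings of real surfaces.

Let $(X,\omega)$ be a compact connected Kähler surface. Let $M\subset X$ be a closed, connected, oriented, $C^\infty$-embedded real surface of genus $g$. We ask when $M$ can be filled by a family of complex curves. The answer is governed by the integer
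$$I_+(M)=1-g+\tfrac12\big([M]^2+c_1(X)[M]\big).$$
For generic $M$ this is the number of positive elliptic complex points minus the number of positive hyperbolic ones, see [Fo]. It equals $1$ for a null-homologous sphere, and $c_1(X)[M]$ for a symplectic surface.

By a *complex curve with boundary on $M$* we mean an effective divisor $D$ on $X\setminus M$ of finite area, counted with multiplicities. The zero divisor is allowed, and $|D|$ denotes the support. These curves carry the weak topology of currents on $X\setminus M$, in which their supports vary continuously. A compact family $\mathcal F$ of them sweeps out the compact set
$$\Gamma=M\cup\bigcup_{D\in\mathcal F}|D|.$$

**Theorem 1.** *Suppose that $I_+(M)\ge1$. Then there exist an effective divisor $C$ on $X$, possibly zero, and a compact connected family $\mathcal F$ of complex curves with boundary on $M$ such that:*

*(1) $\mathcal F$ contains the zero divisor and the restriction of $C$ to $X\setminus M$;*

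*(2) $\operatorname{area}(D)\le K_0\operatorname{area}(M)$ for all $D\in\mathcal F$, where $K_0$ is an absolute constant;*

*(3) $M$ is homologous to $C$, over $\mathbb Z$, in every open neighbourhood of $\Gamma$.*

We call such a family a *filling* of $M$. The surface need not be symplectic, generic or unknotted, and it need not lie on a pseudoconvex boundary. For example, a filling joins every homologically nontrivial smooth two-sphere in $\mathbb{CP}^2$ to an algebraic curve. For null-homologous spheres we obtain the following.

**Theorem 2.** *Let $M$ be any smoothly embedded two-sphere in $Y=\mathbb C^2$, or a null-homologous one in a Stein surface $Y$. Then there is a compact connected family of complex curves in $Y$ with boundary on $M$, of uniformly bounded area and containing the zero divisor, such that $\Gamma$ is compact and $M$ bounds in every neighbourhood of $\Gamma$. The set $\Gamma\setminus M$ has topological dimension at least three, and its closure contains $M$.*

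*In $\mathbb C^2$ the areas are at most $2K_0\operatorname{area}(M)$, every loop having nonzero linking number with $M$ meets one of the curves, and $\Gamma$ lies in the rational hull of $M$. In particular, the rational and polynomial hulls of every smooth two-sphere in $\mathbb C^2$ contain analytic discs.*

**Remark.** 1. The filling problem goes back to Bishop [Bi-2], who found small discs near an elliptic point. Global fillings of spheres by discs were constructed by Bedford and Gaveau [B-G], Gromov [Gro], Eliashberg [E], Bedford and Klingenberg [B-K], Kruzhilin [Kr] and Shcherbina [Sh]; see also [G-S]. All these results require the sphere to lie on a pseudoconvex boundary. Without that assumption a filling by discs may not exist, as Fornæss and Ma showed [F-M]. Theorem 2 says that a filling always exists once curves of arbitrary topology are admitted.

2. To our knowledge, even a single analytic disc in the hull was previously available only under assumptions on the complex points or on the position of the sphere. In $\mathbb C^3$ there are smooth spheres whose hull is nontrivial and contains no analytic disc [I-St].

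3. Ivashkovich and Shevchishin [I-S-1], [I-S-2], responding to a question of Vitushkin, joined *symplectic* spheres to rational curves by families of curves that are holomorphic outside a neighbourhood of the sphere. From them we take the plan of changing the geometry only near $M$ and following the solutions back to the Kähler structure. Their method has no starting curve when $M$ is not symplectic.

4. Nemirovski [N] brought Seiberg–Witten theory into this subject and settled Vitushkin's question for smooth spheres in $\mathbb{CP}^2$. His argument proceeds by contradiction from an adjunction inequality and produces no curves attached to $M$. The existence of a divisor homologous to $M$ in $X$ also belongs to the known circle of adjunction inequalities and relations [K-M], [F-S], [O-S]. What is new in Theorem 1 is the family $\mathcal F$.

5. The hypothesis is sharp. If $I_+\le0$ for both orientations of $M$, then $M$ is isotopic to a surface having a Stein neighbourhood that retracts onto it [Fo, Theorem 1.1]. By Lemma 5.1.1 below, that surface has no filling.

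6. We do not prove that $\mathcal F$ can be chosen to be an arc, and we obtain no control of the topological type or boundary regularity of its members.

### 0.2. Sketch of the proof.

*Step 1: Deformation of the metric.* In a tube of radius $\rho$ around $M$ we make the metric Kähler for an auxiliary complex structure in which $M$ is a complex curve. This changes the metric only by $O(\rho)$. We consider the Seiberg–Witten equations with Taubes's perturbation [T], with the nonlinear term switched off inside the tube.

*Step 2: Insertion of $M$.* Let $L$ be the line bundle dual to $[M]$, and let $s$ be its section vanishing on $M$. We construct a compact perturbation $P_a$ of the $L$-twisted Dirac operator. For the perturbed operator, multiplication by $s$ identifies untwisted solutions exactly with twisted solutions satisfying finitely many linear conditions. The inequality $I_+(M)\ge1$ ensures that these conditions have constant rank. This is a form of the relation of Fintushel–Stern [F-S] and Ozsváth–Szabó [O-S] that holds solution by solution and requires no stretching of a neck. It gives a continuum of solutions leading from the trivial one to a holomorphic section of $L$.

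*Step 3: Shrinking the tube.* All these solutions have energy at most a constant times $\operatorname{area}(M)$, independently of $\rho$. As $\rho\to0$ they converge to holomorphic sections over $X\setminus M$, whose zero divisors form $\mathcal F$.

### 0.3. Domains of meromorphy.

Call a domain $\Omega\subset X$ a *domain of meromorphy* if it coincides with its envelope of meromorphy. A continuity principle along $\mathcal F$ gives the following.

**Theorem 3.** *Suppose that $I_+(M)\ge1$, and let $\Omega\subset X$ be a domain of meromorphy containing $M$.*

*(1) If $[M]\ne0$ in $H_2(X,\mathbb Z)$, then $\Omega$ contains a compact complex curve.*

*(2) If $[M]^2>0$, then $\Omega=X$.*

**Remark.** For $\mathbb{CP}^2$ this is contained in [N], where the solution of the Levi problem over $\mathbb{CP}^2$ is used. Here $X$ is arbitrary. Theorem 3 concerns subdomains of $X$; we make no assertion about many-sheeted envelopes.

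## 1. Deformations.

### 1.1. Spinors.

We use the standard formulas of [Mo]. Let $h$ be the Kähler metric of $X$. Let $S^+=\mathbb C\oplus\Lambda^{0,2}$ and $S^-=\Lambda^{0,1}$ be the canonical spinor bundles, with Clifford multiplication $\gamma$. The map $\gamma$ identifies imaginary self-dual forms with traceless Hermitian endomorphisms of $S^+$. We write sections of $S^+$, or of its twist by a Hermitian line bundle, as $\psi=(\alpha,\beta)$, and we put $\psi_0=(1,0)$.

If the twisting connection has curvature $F$, the Dirac operator is $\mathcal D=\sqrt2(\bar\partial+\bar\partial^*)$, and
$$\mathcal D^*\mathcal D=\nabla^*\nabla+R+\gamma(F^+),\qquad R=\operatorname{diag}(0,\tfrac12\mathrm{scal}),\qquad \gamma(F^+)\psi_0=(-i\Lambda F,\,2F^{0,2}).\tag{1.1.1}$$
Put $q(\psi)=\psi\psi^*-\frac12|\psi|^2$ and $Q=Q(\psi)=q(\psi)-q(\psi_0)$. With $|Q|^2=\operatorname{tr}Q^2$ one has
$$|Q|^2=\tfrac12(|\psi|^2-1)^2+2|\beta|^2,\qquad \langle Q\psi,\psi\rangle=|Q|^2+\langle Q\psi_0,\psi_0\rangle .\tag{1.1.2}$$

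For another metric we keep the bundles $S^\pm$, the section $\psi_0$ and the connection on $\det S^+$. We compose $\gamma$ with the positive self-adjoint isometry between the two metrics. The first formula of (1.1.1) then holds with $R=\frac14\mathrm{scal}+\frac12\gamma(F^+_{\det S^+})$.

We shall use *unique continuation* in the following form [B-M-W]. If $\mathcal D$ is an operator of Dirac type on a connected manifold, $|\mathcal D\xi|\le\mathrm{const}\cdot|\xi|$, and $\xi$ vanishes on a nonempty open set, then $\xi\equiv0$.

Sobolev spaces are denoted by $L^{k,p}$, and $\Delta=-d^*d$ on functions. Put $m=\operatorname{area}(M)$. The letter $K$ stands for absolute constants, and $K_M$ for constants depending on $(X,h,M)$.

### 1.2. Deformation of the metric near $M$.

The induced metric makes $M$ a Riemann surface. The normal connection makes the oriented normal bundle $p:N\to M$ a holomorphic Hermitian line bundle. Identify a neighbourhood of its zero section with a neighbourhood of $M$ by the exponential map. Let $z$ be the tautological section of $p^*N$, so that $|z|$ is the distance to $M$.

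With respect to the complex structure $J'$ of the total space of $N$, the form
$$p^*(\text{area form})+\tfrac i2\partial\bar\partial|z|^2$$
is Kähler near $M$. Its metric $h'$ agrees with $h$ at the points of $M$.

For the metric $h'$ our spinor bundles are the canonical spinor bundles of $J'$, twisted by a Hermitian line bundle $E$ with a connection $e$. Thus, near $M$,
$$S^+=E\oplus(\Lambda^{0,2}_{J'}\otimes E).\tag{1.2.1}$$
We write $\psi=(u,v)$ for this decomposition, to distinguish it from $\psi=(\alpha,\beta)$. Taking determinants gives $2\deg E|_M=c_1(X)[M]-(2-2g)-[M]^2$.

Let $L$ be the Hermitian line bundle obtained by gluing $p^*N$ to the trivial bundle over $X\setminus M$ by means of the unit section $\sigma=z/|z|$. Then $c_1(L)$ is dual to $[M]$, and
$$\deg(E\otimes L)|_M=d+g-1,\qquad d:=\tfrac12\big([M]^2+c_1(X)[M]\big).\tag{1.2.2}$$
The hypothesis $I_+(M)\ge1$ means that $d\ge g$.

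For small $\rho>0$ put
$$V=\{|z|<\rho\},\qquad T=\{\rho\le|z|\le2\rho\},\qquad X_\rho=X\setminus(V\cup T).$$
Let $\chi$ be a fixed cut-off function of $|z|/\rho$, equal to $1$ for $|z|\le\frac32\rho$ and to $0$ on $X_\rho$. Define
$$h_t=h+t\chi(h'-h),\qquad 0\le t\le1.$$
Since $h'-h=O(|z|)$, we have $|h_t-h|\le K_M\rho$, and the curvature of $h_t$ is at most $K_M/\rho$.

Let $b_\sigma$ be the flat connection on $L|_{X\setminus M}$ for which $\sigma$ is parallel. Write the pulled-back connection of $p^*N$ as $b_\sigma+\vartheta$, so that $|\vartheta|\le2/|z|$ near $M$. Then $b=b_\sigma+\chi\vartheta$ is a smooth connection on $L$. Its curvature satisfies
$$|F_b|\le K_M\ \text{on }V,\qquad |F_b|\le K\rho^{-2}\ \text{on }T,\qquad F_b=0\ \text{on }X_\rho .$$
On $V$ the form $F_b$ has type $(1,1)$ for $J'$, and $s=z/\rho$ is a holomorphic section of $L$. Moreover $|\nabla s|\le K/\rho$, and $s=\sigma$ on $\partial V$.

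## 2. The operator $P_a$ and its properties.

In this section the metric is $h_1$, and types of forms on $V$ refer to $J'$. Let $a$ be an imaginary $1$-form on $X$ of class $L^{1,6}\subset C^0$. It defines Dirac operators $\mathcal D_a$ on $S^+$ and $\mathcal D_{b+a}$ on $S^+\otimes L$. On $V$ both have the form $(u,v)\mapsto\sqrt2(\bar\partial u+\bar\partial^*v)$, for the connections $e+a$ and $e+b+a$ respectively.

### 2.1. Definition and estimate.

Call a $(0,2)$-form $v$ on $V$, with values in $E$ or $E\otimes L$, *harmonic* if $\bar\partial\bar\partial^*v=0$. This operator has the principal part of a Laplacian, so its Dirichlet problem has index zero. A harmonic form with zero boundary values satisfies $\bar\partial^*v=0$. The spinor $(0,v)$, extended by zero, then vanishes by unique continuation. Hence the Dirichlet problem is uniquely solvable, and its solution depends smoothly on $a$.

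**Definition 2.1.1.** Let $\psi\in L^{1,6}(S^+\otimes L)$, with $\psi=(u,v)$ on $V$. Let $v_1$ and $v_2$ be the harmonic forms with values in $E$ and $E\otimes L$ such that $sv_1=v_2=v$ on $\partial V$. Put
$$P_a\psi=\sqrt2\,(s\,\bar\partial^*v_1-\bar\partial^*v_2)\ \text{ on }V,\qquad P_a\psi=-\chi\gamma(\vartheta)\psi\ \text{ outside }V.$$

Outside $V$ we have $\mathcal D_{b+a}+P_a=\sigma\mathcal D_a\sigma^{-1}$. On $V$ we have $\bar\partial(P_a\psi)=0$, because $s$ is holomorphic.

**Lemma 2.1.2.** *i) The map $(a,\psi)\mapsto P_a\psi|_V$ is smooth with values in $L^{1,6}(V)$. If $a$ ranges over a bounded subset of $C^\infty(\overline V)$, the operators $P_a:L^{1,q}\to L^{1,q}(V)$ are uniformly bounded for each $2\le q<\infty$.*

*ii) If $(F_e+da)^+=0$ on $V$, then*
$$\int_V|P_a\psi|^2\le K\rho^{-1}\int_{\partial V}|\psi|^2 .\tag{2.1.1}$$
*This holds for all $\rho$ below a threshold that does not depend on $a$.*

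**Proof.** Write $\bar\partial^*(sv_1)=s\bar\partial^*v_1+\tau$. The form $\tau$ is a contraction of $v_1$ with $\nabla s$, so $|\tau|\le K\rho^{-1}|v_1|$. The form $w=sv_1-v_2$ vanishes on $\partial V$, and
$$P_a\psi=\sqrt2(\bar\partial^*w-\tau),\qquad \bar\partial\bar\partial^*w=\bar\partial\tau .$$
Thus $w$ has one more derivative than $v_1$, which proves i).

Since $P_a\psi$ is $\bar\partial$-closed, it is orthogonal to $\bar\partial^*w$ in $L^2(V)$. Therefore
$$\int_V|P_a\psi|^2\le2\int_V|\tau|^2\le K\rho^{-2}\int_V|v_1|^2 .$$
Under the hypothesis of ii), formula (1.1.1) for the Kähler metric $h'$ gives $\nabla^*\nabla v_1+\frac12\mathrm{scal}'\,v_1=0$. Hence $\Delta|v_1|^2\ge-K_M|v_1|^2$. Multiply by $\rho^2-|z|^2$, whose Laplacian is $-4+O(\rho)$, and integrate by parts. For small $\rho$ this yields
$$\int_V|v_1|^2\le K\rho\int_{\partial V}|v_1|^2.$$
Since $|v_1|\le|\psi|$ on $\partial V$, we obtain (2.1.1). q.e.d.

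### 2.2. Division by $s$.

The connection $e+b+a$ defines a Cauchy–Riemann operator on $(E\otimes L)|_M$. By (1.2.2) the degree of this bundle is at least $2g-1$, so the operator is surjective *for every $a$*. This is where the hypothesis of Theorem 1 enters. The kernels $\mathcal V_a$ form a smooth gauge-equivariant complex vector bundle of rank $d$. Let $\Pi_a\psi$ be the $L^2(M)$-projection of $u|_M$ onto $\mathcal V_a$.

For $\psi'\in L^{1,6}(S^+)$, with $\psi'=(u',v')$ on $V$, define $\Psi_a\psi'\in L^{1,6}(S^+\otimes L)$ by
$$\Psi_a\psi'=\sigma\psi'\ \text{ outside }V,\qquad \Psi_a\psi'=(su',\tilde v)\ \text{ on }V.$$
Here $\tilde v$ is the harmonic form with boundary values $sv'$. Call $a$ *admissible* if, near $\overline V$, it is smooth and satisfies $(F_e+da)^+=0$. In that case $\bar\partial^2=0$ on both $E$ and $E\otimes L$ over $V$.

**Lemma 2.2.1.** *For admissible $a$, the map $\Psi_a$ is an isomorphism*
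$$\{\psi':\ \mathcal D_a\psi'=0\text{ on }V\}\longrightarrow\{\psi:\ (\mathcal D_{b+a}+P_a)\psi=0\text{ on }V,\ \Pi_a\psi=0\}.$$

**Proof.** Suppose that $\bar\partial u'+\bar\partial^*v'=0$. Applying $\bar\partial$ shows that $v'$ is harmonic. For $\psi=\Psi_a\psi'$ we therefore have $v_1=v'$ and $v_2=\tilde v$. Thus on $V$
$$(\mathcal D_{b+a}+P_a)\psi=\sqrt2\,s\,(\bar\partial u'+\bar\partial^*v')=0 .$$
Also $\Pi_a\psi=0$, since $su'$ vanishes on $M$.

Conversely, let $\psi=(u,v)$ belong to the right-hand space. Applying $\bar\partial$ to its equation shows that $v$ is harmonic, so $v=v_2$. The equation becomes
$$\bar\partial u+s\,\bar\partial^*v_1=0.\tag{2.2.1}$$
By elliptic regularity $u$ and $v_1$ are smooth in $V$. Restricting (2.2.1) to $M$ gives $u|_M\in\mathcal V_a$, and hence $u|_M=\Pi_a\psi=0$.

Locally, solve $\bar\partial\xi=-\bar\partial^*v_1$. The section $u-s\xi$ is holomorphic and vanishes on $M$, so it is divisible by $s$. Thus $u/s$ is smooth across $M$. The unique preimage of $\psi$ is the spinor equal to $(u/s,v_1)$ on $V$ and to $\psi/\sigma$ outside $V$; these expressions agree on $\partial V$. q.e.d.

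## 3. A continuum of monopoles.

### 3.1. Three systems of equations.

Let $r_0\ge1+\max|\mathrm{scal}_h|$ be a constant, to be fixed in 3.2, and assume that $\rho^{-2}\ge r_0$. Define the step function
$$r=0\ \text{ on }\{|z|<\rho+\rho^2\},\qquad r=\rho^{-2}\ \text{ on }\{\rho+\rho^2\le|z|\le2\rho\},\qquad r=r_0\ \text{ on }X_\rho .$$
We consider three systems for pairs $(a,\psi)$ of class $L^{1,6}$, depending on $t\in[0,1]$. Each consists of the equation
$$\gamma\big((da+\varphi)^+\big)=r\,Q(\psi)\tag{3.1.1}$$
together with the linear equations in the following table.

| System | Metric | Bundle | Linear equations | $\varphi$ |
|---|---|---|---|---|
| $\mathrm I_t$ | $h_t$ | $S^+$ | $\mathcal D_a\psi=0$ | $t\chi F_e$ |
| $\mathrm{II}_t$ | $h_1$ | $S^+\otimes L$ | $\mathcal D_{b+a}\psi+tP_a\psi=0,\ \ \Pi_a\psi=0$ | $\chi F_e$ |
| $\mathrm{III}_t$ | $h_t$ | $S^+\otimes L$ | $\mathcal D_{b+a}\psi=0,\ \ \Pi_a\psi=0$ | $t\chi F_e+(1-t)F_b$ |

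The map $\Pi_a$ always refers to the fixed splitting (1.2.1). We shall pass from $\mathrm I_0$ to $\mathrm I_1$, then from $\mathrm{II}_1$ to $\mathrm{II}_0=\mathrm{III}_1$, and finally to $\mathrm{III}_0$.

The systems are invariant under gauge transformations $X\to S^1$ of class $L^{2,6}$. We choose representatives with $d^*a=0$ for the metric $h$ and with the harmonic part of $a$ in a fixed bounded set. For solutions of $\mathrm I_1$ and $\mathrm{II}_t$ the form $a$ is then admissible, by elliptic regularity.

Equation (3.1.1) does not involve $\psi|_V$. So by Lemma 2.2.1 the map
$$\Psi:(a,\psi')\mapsto(a,\Psi_a\psi')\tag{3.1.2}$$
is a bijection from the solutions of $\mathrm I_1$ to those of $\mathrm{II}_1$. The formula for its inverse and interior regularity in $V$ show that it is a homeomorphism.

On $X_\rho$ we trivialize $L$ by $\sigma$. All the systems coincide there, and (1.1.1) gives
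$$\nabla^*\nabla\alpha+\tfrac{r_0}2(|\psi|^2-1)\alpha=0,\qquad \nabla^*\nabla\beta+\tfrac12\big(r_0|\psi|^2+r_0+\mathrm{scal}\big)\beta=0.\tag{3.1.3}$$

### 3.2. The energy estimate.

For a solution put
$$\mathcal E=\int_X|\nabla\psi|^2+r|Q|^2,$$
where the metric and the connection are those of its Dirac operator.

**Lemma 3.2.1.** *There is an absolute constant $K_1$ such that, for all sufficiently small $\rho$, every solution of each of the systems satisfies $\mathcal E\le K_1m$.*

**Proof.** *Step 1. Estimates in the tube.* For $\rho\le x\le2\rho$, identify $\{|z|=x\}$ with the unit circle bundle of $N$, which has volume $2\pi m$. Let $f(x)$ be the $L^2$-norm of $|\psi|$ on it, and put $B=\max f^2$. Then
$$\rho^{-1}\int_{\partial V}|\psi|^2+\rho^{-2}\int_T|\psi|^2\le KB,\qquad \int_V|\psi|^2\le K\rho^2(B+\mathcal E).\tag{3.2.1}$$
The second inequality follows from the Poincaré inequality on the normal discs and Kato's inequality $|d|\psi||\le|\nabla\psi|$.

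By (1.1.2) we have $|\psi|^2\le1+\sqrt2|Q|$. So the mean of $f^2$ over $[\rho+\rho^2,2\rho]$ is at most $K(m+\sqrt{m\mathcal E})$. Integration along radii gives $|f(x)-f(x')|^2\le K\rho^{-1}|x-x'|\,\mathcal E$. Averaging over an interval of length $\delta\rho$, where $2\rho<\delta<\frac12$, we obtain
$$B\le K\delta\,\mathcal E+K\delta^{-1}\big(m+\sqrt{m\mathcal E}\big).\tag{3.2.2}$$

*Step 2. The Weitzenböck formula.* Put $W=R+\gamma((F_b-\varphi)^+)$, omitting $F_b$ for the systems $\mathrm I_t$. Formulas (1.1.1), (1.1.2) and (3.1.1) give
$$\mathcal E=\int|\mathcal D\psi|^2-\int\langle W\psi,\psi\rangle-\int r\langle Q\psi_0,\psi_0\rangle .\tag{3.2.3}$$

The first term vanishes except for $\mathrm{II}_t$. There it is at most $\int|P_a\psi|^2\le KB$, by (2.1.1) and (3.2.1).

For the second term, note that $|W|\le K_M/\rho$ on $V$ and $|W|\le K\rho^{-2}$ on $T$. On $X_\rho$ we have
$$|\langle W\psi,\psi\rangle|=\tfrac12|\mathrm{scal}|\,|\beta|^2\le\tfrac14r_0|Q|^2.$$
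The second term is therefore at most $\frac14\mathcal E+KB+K_M\rho(B+\mathcal E)$.

For the third term, let $\omega_t$ be the $h_t$-self-dual form corresponding to $\omega$ under the isometry of 1.1. (For $\mathrm{II}_t$ use $\omega_1$.) The difference $\omega_t-\omega$ is supported in $V\cup T$ and is bounded by $K_M\rho$, so its $L^2$-norm is at most $K_M\rho^2$. By (3.1.1) and $d\omega=0$,
$$\int r\langle Q\psi_0,\psi_0\rangle=-i\int(da+\varphi)\wedge\omega_t=-i\int\varphi\wedge\omega_t-i\int da\wedge(\omega_t-\omega).$$
We have $\int|\varphi|\le Km$. Since $\int da\wedge da=0$ and $r\le\rho^{-2}$, we also have
$$\|da\|_{L^2}^2=2\|d^+a\|^2_{L^2}\le K\rho^{-2}(m+\mathcal E).\tag{3.2.4}$$
So the third term is at most $Km+K_M\rho\sqrt{m+\mathcal E}$.

*Step 3. Conclusion.* Altogether,
$$\tfrac34\mathcal E\le K(m+B)+K_M\rho\big(B+\mathcal E+\sqrt{m+\mathcal E}\big).$$
Insert (3.2.2) with a sufficiently small absolute $\delta$, and then take $\rho$ small. q.e.d.

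Now fix $r_0$ so large that also $r_0\operatorname{vol}(X)>4K_1m$. Since $|Q|^2\ge\frac12$ wherever $\alpha=0$, the lemma shows that, for small $\rho$,
$$\alpha\not\equiv0\ \text{ on }X_\rho\ \text{ for every solution.}\tag{3.2.5}$$
In the rest of §3 the number $\rho$ is fixed.

### 3.3. Compactness and the Kähler ends.

**Lemma 3.3.1.** *For each of the three systems, the space of solutions $(t,a,\psi)$ modulo gauge is compact.*

**Proof.** The bounds in this proof may depend on $\rho$. By (3.2.4), $a$ is bounded in $L^{1,2}\subset L^4$. By the inequalities of Kato and Sobolev, $\psi$ is bounded in $L^4$, and hence in $L^{1,2}$.

For $\mathrm{II}_t$ the form $a$ is bounded in $C^\infty(\overline V)$, because $r$ vanishes near $\overline V$. Lemma 2.1.2 then bounds $P_a\psi$ in $L^4$. Thus $\mathcal D\psi$ is bounded in $L^4$ for all three systems.

Pair the weak form of (1.1.1) with $|\psi|^2\psi$. Since $\langle Q\psi,\psi\rangle\ge-\frac12|\psi|^2$, this gives
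$$\int|\psi|^2|\nabla\psi|^2\le\mathrm{const}\int\big(|\psi|^4+|\psi|^2|\mathcal D\psi|^2\big).$$
So $|\psi|^2$ is bounded in $L^{1,2}$, and $\psi$ is bounded in $L^8$.

The equations now bound $a$, and then $\psi$, in $L^{1,4}$. Consequently $a$, $\psi$ and, for $\mathrm{II}_t$, also $P_a\psi$ are bounded in every $L^q$ with $q<\infty$. It follows that $(a,\psi)$ is bounded in $L^{1,6}$. Along a subsequence all lower-order terms, including $P_a\psi$, converge in $L^6$. Ellipticity gives convergence in $L^{1,6}$. q.e.d.

The next computation is that of Witten [W] and Taubes [T], with the weight $r$.

**Lemma 3.3.2.** *i) For a solution of $\mathrm I_0$ or $\mathrm{III}_0$, the connection is integrable, $\beta=0$, and $\alpha$ is a nonzero holomorphic section on $X$.*

*ii) Up to gauge, $\mathrm I_0$ has only the solution $(0,\psi_0)$. The kernel of its linearization consists of infinitesimal gauge transformations.*

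**Proof.** Here the metric is $h$, and the curvature $F$ of the twisting connection satisfies
$$2F^{0,2}=r\bar\alpha\beta,\qquad i\Lambda F=\tfrac r2(1-|\alpha|^2+|\beta|^2).$$
Therefore
$$0=\|\bar\partial\alpha+\bar\partial^*\beta\|^2=\|\bar\partial\alpha\|^2+\|\bar\partial^*\beta\|^2+\int r|\alpha|^2|\beta|^2 .$$
So $F^{0,2}=0$, the sections $\alpha$ and $\bar\beta$ are holomorphic, and their product vanishes on $X_\rho$. Now i) follows from (3.2.5).

For $\mathrm I_0$ we have $\int r(1-|\alpha|^2)=2\int i\Lambda F=0$. Hence
$$\int|\nabla\alpha|^2=\int\tfrac r2(1-|\alpha|^2)|\alpha|^2=-\int\tfrac r2(1-|\alpha|^2)^2 .$$
Thus $\alpha$ is parallel and of unit length.

The linearized equations at $(0,\psi_0)$ are
$$\bar\partial\dot\alpha+\dot a^{0,1}+\bar\partial^*\dot\beta=0,\qquad 2\bar\partial\dot a^{0,1}=r\dot\beta,\qquad i\Lambda d\dot a=-r\operatorname{Re}\dot\alpha .$$
The first two give $2\bar\partial\bar\partial^*\dot\beta+r\dot\beta=0$, so $\dot\beta=0$. After an infinitesimal gauge transformation $\dot\alpha$ is real. Then $\dot a=\partial\dot\alpha-\bar\partial\dot\alpha$, and the third equation reads $\Delta\dot\alpha=r\dot\alpha$. Hence $\dot\alpha=0$ and $\dot a=0$. q.e.d.

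### 3.4. Counting solutions.

Pairs with $\psi\not\equiv0$, taken modulo gauge, form a Banach manifold. Each system defines a smooth section of a Banach bundle over it. By Lemma 2.1.2 i), the term $P_a\psi$ contributes a compact operator to the linearization, so these sections are Fredholm.

The usual index formula [Mo] gives index $0$ for $\mathrm I_t$. For the other two systems it gives $[M]^2+c_1(X)[M]=2d$ before the condition $\Pi_a\psi=0$ is imposed. Since $\mathcal V_a$ has real dimension $2d$, all our systems have index zero.

We use the local degree modulo $2$ [Sm]. To a compact open subset $Z$ of the zero set of such a section it assigns a number $n(Z)\in\mathbb Z/2$. This is the number of zeros near $Z$ of any sufficiently small perturbation that is transversal there. If $Z$ is compact and open in the zero set of a one-parameter family, then $n(Z_t)$ does not depend on $t$.

**Lemma 3.4.1.** *If $Z$ is a compact open set of solutions of $\mathrm I_1$, then $n(\Psi(Z))=n(Z)$.*

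**Proof.** In both $\mathrm I_1$ and $\mathrm{II}_1$, add to $\varphi$ an imaginary self-dual form $\eta\in L^6$ that vanishes outside $X_\rho$. The map (3.1.2) remains a homeomorphism of solution sets, jointly in $\eta$. It is enough to find arbitrarily small $\eta$ for which the solutions near $Z$ and their images are all transversal.

Consider first $\mathrm I_1$. Let $(\xi,\zeta)$ annihilate the image of the linearization in $(a,\psi,\eta)$, where $\xi$ is a spinor and $\zeta$ is a self-dual form. Varying $\eta$ gives $\zeta=0$ on $X_\rho$. Varying $a$ then gives $\xi=0$ on the open set $X_\rho\cap\{\psi\ne0\}$, which is nonempty by (3.2.5). The adjoint system is of Dirac type with bounded lower-order terms, so $(\xi,\zeta)=0$ by unique continuation. By the Sard–Smale theorem, the solutions near $Z$ are transversal for generic small $\eta$.

Let $(a,\psi')$ be such a solution, and put $\psi=\Psi_a\psi'$. Let $(\dot a,\dot\psi)$ solve the linearization of $\mathrm{II}_1$ at $(a,\psi)$, with $d^*\dot a=0$. Then $d^+\dot a=0$ near $\overline V$, so the forms $a_\varepsilon=a+\varepsilon\dot a$ are admissible.

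The operator $\mathcal D_a:L^{1,6}(X)\to L^6(V)$ has a bounded right inverse. Indeed, no nonzero element of the finite-dimensional space $\ker\mathcal D_a^*$ vanishes on $X_\rho$, so data on $V$ can be extended orthogonally to this space. Hence there is a smooth family $\psi'_\varepsilon$, equal to $\psi'$ at $\varepsilon=0$, with $\mathcal D_{a_\varepsilon}\psi'_\varepsilon=0$ on $V$.

Take derivatives at $\varepsilon=0$. The spinor $\dot\psi-\partial_\varepsilon(\Psi_{a_\varepsilon}\psi'_\varepsilon)$ lies in the right-hand space of Lemma 2.2.1. It therefore equals $\Psi_a\phi$ for some $\phi$ with $\mathcal D_a\phi=0$ on $V$. Put $\dot\psi'=\partial_\varepsilon\psi'_\varepsilon+\phi$. The pair $(\dot a,\dot\psi')$ solves the linearization of $\mathrm I_1$ on $V$ by construction. It also does so outside $V$, where $\sigma\dot\psi'=\dot\psi$.

By transversality, $\dot a=0$ and $\dot\psi'=i\lambda\psi'$ for a real constant $\lambda$. Then $\dot\psi=i\lambda\psi$. So the linearization of $\mathrm{II}_1$ has no kernel modulo gauge. Having index zero, it is surjective. q.e.d.

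Glue the three compact spaces of Lemma 3.3.1, using $\Psi$ and the equality $\mathrm{II}_0=\mathrm{III}_1$. Denote the resulting compact space by $\mathcal M_\rho$, and the connected component of the solution $(0,\psi_0)$ of $\mathrm I_0$ by $\mathcal K_\rho$.

**Proposition 3.4.2.** *The continuum $\mathcal K_\rho$ contains a solution of $\mathrm{III}_0$.*

**Proof.** Suppose not. In a compact Hausdorff space every component is the intersection of the open and closed sets containing it. So some open and closed set $Z\supset\mathcal K_\rho$ contains no solution of $\mathrm{III}_0$. The count $n$ of its slices is constant along each of the three homotopies, and is preserved by $\Psi$. By Lemma 3.3.2 it equals $1$ at $\mathrm I_0$, whereas it equals $0$ at $\mathrm{III}_0$. This is a contradiction. q.e.d.

## 4. Construction of the family of curves.

### 4.1. Shrinking the tube.

**Lemma 4.1.1.** *Let $\rho_j\to0$ and $(a_j,\psi_j)\in\mathcal M_{\rho_j}$. Then a subsequence converges in $C^\infty$ on compact subsets of $X\setminus M$ to a pair $(a,(\alpha,0))$. The connection $a$ is integrable, and $\alpha$ is a nonzero holomorphic section whose divisor has area at most $K_1m/2\pi$.*

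**Proof.** *Step 1. Convergence.* The integral $\int r$ is bounded independently of $\rho$. By Lemma 3.2.1 and the Cauchy–Schwarz inequality, so is $\int r|Q|$. Hence $d^+a_j$ is bounded in $L^1$. By (3.2.4), replacing $h_t$ by $h$ changes $d^+a_j$ by $O(\rho_j)$ in $L^1$. The Green kernel of $d^+\oplus d^*$ is integrable, so $a_j$ is bounded in $L^1(X)$.

On $X_{\rho_j}$ the functions $|\psi_j|^2$ have bounded integrals, and (3.1.3) gives $\Delta|\psi_j|^2\ge-r_0|\psi_j|^2$. They are therefore uniformly bounded on compact subsets of $X\setminus M$. Interior elliptic estimates now bound all derivatives of $(a_j,\psi_j)$ on such subsets. A subsequence converges to a pair $(a,\psi)$ that satisfies (3.1.3) and
$$\int_{X\setminus M}|\nabla\psi|^2+r_0|Q|^2\le K_1m .\tag{4.1.1}$$
By the choice of $r_0$, we have $\alpha\not\equiv0$.

*Step 2. Holomorphy.* Let $w$ be either $|\beta|$ or $\max(|\alpha|-1,0)$. By (3.1.3) and Kato's inequality, $\Delta w\ge\frac12w$ on $X\setminus M$. By (4.1.1), $w$ is of class $L^{1,2}$.

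Since $M$ has codimension two, it has zero $L^{1,2}$-capacity. Thus $w$ is an $L^{1,2}$-limit of nonnegative functions with compact support in $X\setminus M$, and it may itself be used as a test function. This gives $\int|dw|^2+\frac12w^2\le0$. Hence $\beta=0$ and $|\alpha|\le1$. The equations reduce to
$$\bar\partial_a\alpha=0,\qquad(da)^{0,2}=0,\qquad i\Lambda\,da=k:=\tfrac{r_0}2(1-|\alpha|^2).$$

*Step 3. Area.* These equations imply
$$\tfrac12\Delta|\alpha|^2=|\nabla\alpha|^2-k|\alpha|^2,\qquad \tfrac12\Delta\log(|\alpha|^2+\varepsilon)=\frac{\varepsilon|\nabla\alpha|^2}{(|\alpha|^2+\varepsilon)^2}-\frac{k|\alpha|^2}{|\alpha|^2+\varepsilon}.$$
The functions under $\Delta$ have gradients in $L^2$, and the right-hand sides are integrable. Since $M$ has zero capacity, both right-hand sides have integral zero.

Let $D$ be the divisor of $\alpha$. By the Poincaré–Lelong formula, the first fraction converges weakly, as $\varepsilon\to0$, to $2\pi$ times the area measure of $D$. Therefore
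$$2\pi\operatorname{area}(D)\le\int k=\int|\nabla\alpha|^2+k(1-|\alpha|^2)=\int|\nabla\alpha|^2+r_0|Q|^2\le K_1m .$$
q.e.d.

### 4.2. Proof of Theorem 1.

Take $\rho_j\to0$, and choose a solution of $\mathrm{III}_0$ in each $\mathcal K_{\rho_j}$. By Lemma 3.3.2 it defines an effective divisor $C_j$ on $X$ in the class $[M]$. These divisors all have area $\int_M\omega$. By Bishop's compactness theorem [Bi-1], we may assume that they converge to an effective divisor $C$.

Let $\mathcal X$ be the set of all limits $(a,\alpha)$ of subsequences of sequences $(a_j,\psi_j)\in\mathcal K_{\rho_j}$. It is compact in $C^\infty(X\setminus M)$. Define $\mathcal F$ to be the set of divisors of its elements. The divisor depends continuously on $(a,\alpha)$, as one sees in local holomorphic frames. So $\mathcal F$ is compact. It satisfies (1), and it satisfies (2) with $K_0=K_1/2\pi$.

*Connectedness.* The map $(a,\psi)\mapsto(1-\chi)|\alpha|^2$ is gauge invariant and compatible with $\Psi$. It sends $\mathcal K_{\rho_j}$ onto a continuum $\mathcal K'_j$ in the metrizable space $C^0(X\setminus M)$. These continua contain the functions $1-\chi$, which converge to $1$. By Lemma 4.1.1, any sequence of points chosen from them with $j\to\infty$ has a convergent subsequence. Hence their upper limit
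$$\mathcal K'=\{|\alpha|^2:(a,\alpha)\in\mathcal X\}$$
is connected. The function $|\alpha|^2$ determines the divisor of $\alpha$. The resulting surjection $\mathcal K'\to\mathcal F$ is continuous because $\mathcal X$ is compact. So $\mathcal F$ is connected.

*Homology.* Let $O$ be an open neighbourhood of $\Gamma$. For large $j$, every solution in $\mathcal K_{\rho_j}$ has $\alpha\ne0$ everywhere on $X\setminus O$. Otherwise Lemma 4.1.1 would produce a member of $\mathcal F$ meeting $X\setminus O$.

The zeros of $\alpha$ therefore define a class $[\alpha=0]\in H_2(O,\mathbb Z)$, dual to its relative Euler class. This class is locally constant on each of the three parts of $\mathcal K_{\rho_j}$. Put
$$\kappa=[\alpha=0]\ \text{ for }\mathrm I_t,\qquad \kappa=[\alpha=0]-[M]\ \text{ for }\mathrm{II}_t\text{ and }\mathrm{III}_t .$$

The two definitions agree under $\Psi$. To see this, extend $s$ by $\sigma$ to a continuous section of $L$; its zero class is $[M]$. If $\psi=\Psi_a\psi'$, the sections $\alpha$ and $s\alpha'$ coincide outside $V\Subset O$. Hence $[\alpha=0]=[M]+[\alpha'=0]$.

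Thus $\kappa$ is constant on $\mathcal K_{\rho_j}$. It vanishes at $(0,\psi_0)$, so $[C_j]=[M]$ in $H_2(O,\mathbb Z)$. Finally, the integral cycles $C_j$ converge to $C$, whose support lies in $\Gamma$. So $[C_j]=[C]$ in $H_2(O,\mathbb Z)$ for large $j$. This proves (3). q.e.d.

## 5. Continuity principles and hulls.

### 5.1. Stein surfaces.

**Lemma 5.1.1.** *If $M$ lies in a Stein open set $Y\subset X$, then every filling of $M$ has $\Gamma\subset Y$ and $C=0$.*

**Proof.** Let $\lambda$ be a strictly plurisubharmonic exhaustion of $Y$ with $\lambda<0$ on $M$. The condition $|D|\subset Y$ is open in $\mathcal F$. By the maximum principle it is equivalent to the closed condition $|D|\subset\{\lambda\le0\}$. It holds for the zero divisor, and therefore for all $D\in\mathcal F$. Since $Y$ contains no compact curves, $C=0$. q.e.d.

**Proof of Theorem 2.** Every relatively compact open subset of a Stein manifold is biholomorphic to an open subset of a projective manifold [St], [D-L-S]. Apply this to a relatively compact Stein domain containing $M$. Since $I_+(M)=1$, Theorem 1 and Lemma 5.1.1 give the required family.

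The sphere $M$ bounds in every neighbourhood of $\Gamma$, so the restriction $\check H^2(\Gamma)\to H^2(M)=\mathbb Z$ in Čech cohomology is zero. Hence $\check H^3(\Gamma,M)\ne0$, and $\Gamma\setminus M$ has dimension at least three.

If a point of $M$ were not in the closure of $\Gamma\setminus M$, the boundary of a small normal disc at that point would miss $\Gamma$. Then $M$ would bound in the complement of this circle. That is impossible, since $M$ meets the disc exactly once.

For $Y=\mathbb C^2$, take $X=\mathbb{CP}^2$. First rescale $M$ into a ball on which Fubini–Study and Euclidean areas nearly agree. By Lemma 5.1.1 the curves stay in this ball, which gives the area bound. A loop disjoint from $\Gamma$ does not link $M$, because $M$ bounds in its complement.

Finally, a polynomial without zeros on $M$ has a holomorphic logarithm near $M$, since $M$ is simply connected. Cut each curve along the boundary of a thin tube around $M$. The argument principle shows that the polynomial has no zeros on the curve. So $\Gamma$ lies in the rational hull. q.e.d.

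### 5.2. Domains of meromorphy.

Let $\Omega$ be as in Theorem 3, and put $Z=X\setminus\Omega$. We use two classical properties of this compact set.

(P1) The restriction to $Z$ of a smooth strictly plurisubharmonic function has no local maximum. This follows from Levi's theorem on meromorphic extension across strictly pseudoconcave hypersurfaces and isolated points.

(P2) Let $A$ be a compact curve with negative definite intersection matrix. If $Z\setminus A$ misses a neighbourhood of $A$, then $A\subset\Omega$. Indeed, $A$ contracts to finitely many normal points [Gra], and meromorphic functions extend across such points.

Write $dd^c=\frac i\pi\partial\bar\partial$. The next lemma is standard.

**Lemma 5.2.1.** *Let $\Sigma$ be a complex curve in a complex surface. Let $\theta$ be a smooth real $(1,1)$-form with positive integral over each compact irreducible component of $\Sigma$. Then near any compact subset of $\Sigma$ there is a smooth function $\lambda$ with $\theta+dd^c\lambda>0$.*

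**Proof.** Solve the Poisson equation on the normalization of $\Sigma$, allowing small logarithmic poles over the singular points. This gives a function $\lambda$ that tends to $-\infty$ at those points and satisfies $\theta+dd^c\lambda>0$ along the regular part.

Near each singular point, take local coordinates $w$ and replace $\lambda$ by its regularized maximum with $n|w|^2-n'$, where $n'\gg n\gg1$. Extend the result smoothly off $\Sigma$, keeping the expression $n|w|^2-n'$ near the singular points. Finally add a large multiple of $\sum\chi_i|f_i|^2$, where the $f_i$ are reduced local equations of $\Sigma$ and $\{\chi_i\}$ is a partition of unity. q.e.d.

**Lemma 5.2.2.** (Continuity principle.) *Let $D_k\to D$ in the family $\mathcal F$ constructed in 4.2, with $|D_k|\subset\Omega$. If no connected component of $|D|$ is compact, then $|D|\subset\Omega$.*

**Proof.** We may assume that the corresponding pairs $(a_k,\alpha_k)\in\mathcal X$ converge to $(a,\alpha)$. Then
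$$dd^c\log|\alpha_k|=[D_k]-\theta_k,\qquad \theta_k=\tfrac i{2\pi}da_k\longrightarrow\theta=\tfrac i{2\pi}da .$$

Let $A_1,\dots,A_l$ be the compact irreducible components of $D$, and let $A$ be their union. They are finite in number because $D$ has finite area. Since $\theta$ is exact, $D\cdot A_i=0$. So the part of $D$ supported on $A$ has nonpositive intersection with each $A_i$. The intersection is negative for some $A_i$ in each connected component of $A$, because that component meets a noncompact component of $D$. By Zariski's lemma, the intersection matrix of $A$ is negative definite.

Choose $0<\mu_i<1$ with $(\sum\mu_iA_i)\cdot A_j<0$ for all $j$. Put $\ell=\sum\mu_i\log|s_i|$, where $s_i$ is a section defining $A_i$, measured in a smooth metric. Then $dd^c\ell=\sum\mu_i[A_i]-\eta$ with $\eta$ smooth, and $\int_{A_j}(\theta-\eta)>0$.

By Lemma 5.2.1 there are a neighbourhood $U\Subset X\setminus M$ of $A\cup(Z\cap|D|)$ and a function $\lambda$ with $\theta-\eta+dd^c\lambda>0$ on $\overline U$. For large $k$ the function
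$$f_k=\ell-\log|\alpha_k|+\lambda$$
is strictly plurisubharmonic near $(Z\cap U)\setminus A$. It is upper semicontinuous on $Z\cap\overline U$, with value $-\infty$ on $Z\cap A$.

By (P1), $f_k$ is bounded on $Z\cap U$ by its supremum on $Z\cap\partial U$. The latter set misses $|D|$, so the bound is uniform in $k$. In the limit, $\ell-\log|\alpha|$ is bounded above on $(Z\cap U)\setminus A$. But this function tends to $+\infty$ along $|D|$, because all $\mu_i<1$. Hence $Z\setminus A$ misses a neighbourhood of $|D|$, and (P2) completes the proof. q.e.d.

**Proof of Theorem 3.** The set of $D\in\mathcal F$ with $|D|\subset\Omega$ is open and contains the zero divisor.

Suppose that it is not closed. By Lemma 5.2.2, some sequence $D_k$ in it has a limit with a compact connected component. For large $k$, the part of $D_k$ near this component is a nonzero compact divisor $G$ in $\Omega$. It satisfies $G^2=D_k\cdot G=0$ and $G\cdot[M]=0$. This gives (1). Since $[M]=[C]$ has type $(1,1)$, the Hodge index theorem excludes this case when $[M]^2>0$.

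Suppose now that the set is closed. Then it is all of $\mathcal F$, so $|C|\subset\Omega$. This again gives (1).

If $[M]^2=C^2>0$, then $X$ is projective and $C$ is big. So $nC$ is linearly equivalent to $H+G$ for some $n>0$, with $H$ ample and $G$ effective. For suitable metrics, the function $\log|s_G|-n\log|s_C|$ is strictly plurisubharmonic outside $|C|\cup|G|$. Since $Z$ misses $|C|$, property (P1) gives $Z\subset|G|$.

By Thullen's extension theorem, $Z$ is then a union of irreducible components of $G$. These are disjoint from $C$, so their intersection matrix is negative definite by the Hodge index theorem. By (P2), $Z$ is empty. q.e.d.

### 5.3. Examples.

**Example 1.** The sphere $\{|w_1|^2+|w_2|^2=1,\ \operatorname{Im}w_2=0\}$ in $\mathbb C^2$ is filled by the discs $\{w_2=t,\ |w_1|^2<1-t^2\}$, $-1\le t\le1$. Both ends of this family are the zero divisor. In the null-homologous case it is property (3) that rules out the trivial family.

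**Example 2.** Let $A\subset X$ be an exceptional curve of the first kind, and let $M$ be any smoothly embedded sphere homologous to $A$. Then $I_+(M)=1$, and $A$ is the only effective divisor in its class. So a filling joins $M$ to $A$ itself.

**Example 3.** Let $M\subset\mathbb{CP}^2$ have degree $k>0$. With the opposite orientation it is not homologous to an effective divisor, so Theorem 1 forces $1-g+\frac12(k^2-3k)\le0$. This is the inequality $g\ge\frac12(k-1)(k-2)$ of Kronheimer and Mrowka [K-M]. In the same way, Theorem 1 and Lemma 5.1.1 recover the adjunction inequality in Stein surfaces [L-M], [N]. Neither inequality was used above.
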